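\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\eps{\varepsilon}
\def\nl{\mathfrak e}
\def\1{\mathbf 1}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\ER{Erd\H{o}s--R\'enyi }

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\title{Critical Exponents for Explosive Percolation\\ with Many Choices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \ER process, the Bohman--Frieze process and every other bounded-size Achlioptas process, the giant component initially grows linearly. The rules of explosive percolation are predicted to have different critical exponents. The scaling theory behind this prediction was developed by da Costa, Dorogovtsev, Goltsev and Mendes for the minimum rule, in which each end of the new edge is the vertex with the smallest component among $m$ random vertices. It assumes that the component size distribution becomes self-similar at the critical time $t_c$.

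We prove this scaling hypothesis, for the cumulative distribution, for every sufficiently large fixed $m$. In the limit of many vertices, the giant component at time $t_c+\eps$ has density asymptotic to a constant times $\eps^{\beta}$, where $\beta=e^{-(1+o(1))m/\log 2}$. The susceptibility and the critical size distribution also obey exact power laws, and the exponents satisfy the predicted scaling relations. The proof constructs a self-similar solution of the rate equations and shows, by means of a Lyapunov function based on optimal transport, that it attracts the solution started from the empty graph.
\end{abstract}

\section{Introduction}

Erd\H{o}s and R\'enyi \cite{ER} showed that when random edges are added to $n$ isolated vertices, a giant component appears after about $n/2$ steps. This transition is described by a few power laws. At distance $\eps$ from the critical time, the susceptibility is of order $\eps^{-1}$, the large finite components have size of order $\eps^{-2}$, and the giant has density of order $\eps$. A basic question is which other random graph processes share these exponents, and what replaces them in those that do not.

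Achlioptas processes are the standard setting for this question. In each step several random edges are offered and a rule selects one. Bohman and Frieze \cite{BF} showed that a simple rule delays the giant. Janson and Spencer \cite{JS} and Kang, Perkins and Spencer \cite{KPS} found that the Bohman--Frieze process nevertheless resembles the \ER process near its critical time. Riordan and Warnke \cite{RWbs} then proved that all bounded-size rules have the \ER exponents.

Rules that compare arbitrarily large components look very different. For the product rule, simulations led Achlioptas, D'Souza and Spencer \cite{ADS} to conjecture that the giant appears with a jump, which they called explosive percolation. Riordan and Warnke \cite{RWcont} proved that there is no jump. They expect \cite{RWbs} that the giant instead has density asymptotic to $c\eps^\beta$ for some $0<\beta<1$.

The most detailed predictions are due to da Costa, Dorogovtsev, Goltsev and Mendes \cite{dC1,dC2,dC3}. In their \emph{minimum rule} one samples two groups of $m$ vertices, takes from each group a vertex whose component is smallest, and joins the two. This is the product rule applied to the $m^2$ edges between the groups. Assuming a scaling form for the component size distribution, they expressed all exponents in terms of $\beta$ and computed $\beta$ numerically from a nonlinear eigenvalue problem. Hoagland and Durrett \cite{HD} derived such relations for more rules, again assuming the scaling form, and asked how fast $\beta$ tends to zero with $m$.

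In this paper we prove the scaling form and the existence of the exponents for all sufficiently large $m$. We know of no earlier proof that the exponent $\beta$ exists for any of these deterministic explosive rules. Convergence to self-similarity at gelation is known for the exactly solvable multiplicative kernel \cite{MP}, which is the case $m=1$, and profiles with anomalous exponents have been constructed for the diagonal kernel \cite{BNV}. Our threshold for $m$ is not explicit, and the proof does not cover $m=2$ or the two-edge product rule.

\section{Preliminaries}

Throughout, $m$ is fixed as $n\to\infty$, the $2m$ vertices of a step are independent and uniform, and time $t$ means $\lfloor tn\rfloor$ steps.

\paragraph{Notation.}
We write $f\lesssim g$ for $f\le Cg$. Until the end of Section~\ref{sec:sub}, the constants $c,C>0$ do not depend on $m$, and $o(1)$ refers to $m\to\infty$. The symbol $\nl$ denotes a \emph{negligible} quantity, one that is $O(m^{-k})$ for every $k$. Like $C$, it may change from line to line.

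\paragraph{The Rate Equations.}
Let $\mu_k(t)$ solve
\begin{equation}\label{rate}
\mu_k'=k\Big(\sum_{i+j=k}q_iq_j-2q_k\Big),\qquad q_k=T(t,k-1)^m-T(t,k)^m,
\end{equation}
where $T(t,y)=1-\sum_{k\le y}\mu_k(t)$. Put $\rho(t)=T(t,\infty)$. The system is triangular, so it has a unique solution. Riordan and Warnke \cite[Theorem 1]{RWde} proved that a well-behaved merging rule follows its rate equations when their solution is unique, and the minimum rule is among their examples. Thus, with $\mu_1(0)=1$, the proportion of vertices in components of size $k$ at time $t$ tends in probability to $\mu_k(t)$, and the proportion in the largest component tends to $\rho(t)$. From now on we study \eqref{rate}.

For a nonincreasing function $Q\ge0$ on $(0,\infty)$, with $q=-dQ$, let
\[
I[Q](\xi)=\int_{(0,\xi]}y\,q(dy)=\int_0^\xi Q-\xi Q(\xi),\qquad
J[Q](\xi)=\int_{(0,\xi]}y\,Q(\xi-y)\,q(dy).
\]
Summing \eqref{rate} over $k\le y$ gives $\partial_tT=2J[T^m]$. By Fubini's theorem,
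\begin{equation}\label{intJ}
\int_0^\xi J[Q]\le I[Q](\xi)\int_0^\xi Q\le\Big(\int_0^\xi Q\Big)^2,
\end{equation}
with equality for $\xi=\infty$ if $Q$ is integrable. Also $2J[Q]=(1-\xi\partial_\xi)(Q*Q)$.

Given $Q_1,Q_2$, put $d=Q_1-Q_2$ and $D(\xi)=\int_0^\xi d$, both extended by zero to $\xi<0$. Put $\bar Q=(Q_1+Q_2)/2$ and $\bar q=-d\bar Q$. Then $J[Q_1]-J[Q_2]=(1-\xi\partial_\xi)(d*\bar Q)$, so for almost every $\xi\le R$,
\begin{multline}\label{diffJ}
J[Q_1]-J[Q_2]=\bar Q(R)\big(D(\xi)-\xi d(\xi)\big)\\
+\int_{(0,R]}\Big[D(\xi)-D(\xi-y)+\xi\big(d(\xi-y)-d(\xi)\big)\Big]\bar q(dy).
\end{multline}

We also need a version of the component-counting argument of \cite{RWcont}. The function $\min(k/y,1)$ is subadditive in $k$, and its sum over components drops by $1$ when two finite components larger than $y$ merge. Hence $(1-T(t,y))/y+\sum_{k>y}\mu_k/k$ decreases at rate at least $(T(t,y)^m-\rho^m)^2$, and
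\begin{equation}\label{count}
\int_{t_1}^{t_2}\big(T(t,y)^m-\rho(t)^m\big)^2dt\le\frac{T(t_2,y)-T(t_1,y)}y+\sum_{k>y}\frac{\mu_k(t_1)}k\le\frac{T(t_2,y)}y.
\end{equation}

\paragraph{Susceptibility.}
Let $\chi(t)=\int_0^\infty T(t,y)\,dy$ and $t_c=\sup\{t:\chi(t)<\infty\}$. By \eqref{intJ}, the truncations $\chi_y=\int_0^yT$ satisfy $\chi_y'\le2\chi_y^2$. So $\chi(t)\to\infty$ as $t\uparrow t_c$ if $t_c$ is finite. For $t<t_c$ we have $\rho(t)=0$, and $\chi(t)$ is the limit in probability of the mean size of the component of a random vertex \cite[Theorem 1]{RWsub}.

\paragraph{Horizontal and Vertical Distances.}
Let $Q,Q_*$ be nonincreasing with generalized inverses $x,x_*$, and let $\Omega$ be the region between their graphs in the $(\xi,p)$-plane. Then $\int|Q-Q_*|\,d\xi=\int|x-x_*|\,dp$, and
\begin{equation}\label{area}
\int(Q-Q_*)^2d\xi=2\iint_\Omega|p-Q_*(\xi)|,\qquad\int(x-x_*)^2dp=2\iint_\Omega|\xi-x_*(p)|.
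\end{equation}
Bounds on the slope of $Q_*$ alone therefore compare the two $L^2$ distances.

\section{Main Results}

The theorems hold for any initial probability distribution $(\mu_k(0))$ supported on $\{1,\dots,k_0\}$, provided that $m\ge m_0(k_0)$. The empty graph is the case $k_0=1$. All exponents are determined by one number $\alpha=\alpha(m)>0$, which does not depend on the initial distribution:
\[
\sigma=1-(2m-1)\alpha,\qquad\beta=\frac\alpha\sigma,\qquad\gamma=\frac{1-\alpha}\sigma .
\]
Equivalently, $1/\sigma=1+(2m-1)\beta$ and $\gamma=1+2(m-1)\beta$, as predicted in \cite{dC3}.

\subsection{Barely Subcritical Regime}

In the \ER process the size distribution at time $t_c-\eps$ has a limit shape on the scale $\eps^{-2}$, and $\gamma=1$. For the minimum rule there is also a limit shape, on a different scale, and $\gamma>1$.

\begin{thm}\label{thm:sub}
There are a number $\alpha=e^{-(1+o(1))m/\log2}$ and a positive decreasing integrable function $P$, both depending only on $m$, such that the following holds. The time $t_c$ is finite, and for some $A_0,K_0>0$,
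\[
\frac{T(t_c-\eps,\,K_0\eps^{-1/\sigma}\xi)}{A_0\eps^{\beta}}\longrightarrow P(\xi)\quad\text{in }L^1(0,\infty)\text{ as }\eps\downarrow0.
\]
In particular $\chi(t_c-\eps)\sim c_-\eps^{-\gamma}$ for some $c_->0$.
\end{thm}

\subsection{Vertices in Small Components}

For a bounded-size rule, the proportion of vertices in components larger than $k$ at the critical time is of order $k^{-1/2}$ \cite{RWbs}. Here the tail is far heavier.

\begin{thm}\label{thm:crit}
There is $c_0>0$ such that $T(t_c,k)\sim c_0k^{-\alpha}$ as $k\to\infty$.
\end{thm}

\subsection{Barely Supercritical Regime}

For a bounded-size rule $\rho(t_c+\eps)\sim c\eps$ \cite{JS,RWbs}. The next theorem gives the power law that replaces this. It also shows that the giant appears exactly at $t_c$.

\begin{thm}\label{thm:sup}
As $\eps\downarrow0$, the function $\eps^{-\beta}T(t_c+\eps,\eps^{-1/\sigma}\xi)$ converges in $L^1(0,R)$, for every $R$, to a nonincreasing function $P_+(\xi)$. Moreover $c_+=P_+(\infty)$ is positive and
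\[
\rho(t_c+\eps)\sim c_+\eps^\beta .
\]
\end{thm}

Thus $\log_{10}\beta\sim-0.626\ldots m$, which answers the question in \cite{HD}. The slope fitted there to numerical values for $2\le m\le20$ is $-0.615$. Our statements concern $T$, and we do not prove pointwise asymptotics for the individual $\mu_k$.

\medskip

The proof follows a simple picture. Most of the mass in large components lies between some size $K$ and $2K$. The rule selects from a thin \emph{front} near $K$, which holds a fraction of order $1/m$ of this mass, and returns the selected mass near $2K$. An exponentially small fraction is left behind in a \emph{wake}, and this loss determines $\alpha$. Each merger averages two nearby sizes, so the shape of the distribution relaxes over about $m^2$ doublings of $K$.

We measure the relaxation by a transport distance from a smooth self-similar solution, so that no regularity of the true solution is needed. The decrease of a transport distance under averaging goes back to Tanaka \cite{Tan}. Here the dissipation acts only at the front, and we add small correction terms in the manner of hypocoercivity \cite{Vil}.

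Section~\ref{sec:prof} constructs $P$. Theorems~\ref{thm:sub}, \ref{thm:crit} and~\ref{thm:sup} are proved in Sections~\ref{sec:sub}, \ref{sec:crit} and~\ref{sec:sup}.

\section{The Self-Similar Profile}\label{sec:prof}

We solve by shooting the eigenvalue problem that was studied numerically in \cite{dC3}. Put $z=m^{-9/10}$.

\begin{prop}\label{prop:P}
For large $m$ there are $\alpha,\kappa_*>0$ and a positive decreasing $P\in C^1(0,\infty)$ such that, with $Q_*=P^m$, $q_*=-Q_*'$, $j_*=J[Q_*]$ and $a_*=\alpha\kappa_*$,
\begin{equation}\label{prof}
j_*+\kappa_*\xi P'+a_*P=0,\qquad\int_0^\infty Q_*=1,
\end{equation}
and the following hold.
\begin{itemize}
\item[(i)] $\kappa_*\to\log2$, $\log(1/\alpha)=m/\kappa_*+O(1)$, and $\xi^\alpha P(\xi)$ has a positive limit at $0$.
\item[(ii)] $P=1-\log_2\xi+o(1)$ on $[1,2]$, $P(2+z)\le\nl$, and $P\lesssim\xi^{-2}$.
\item[(iii)] $\xi|P'|\lesssim e^{-1.4m(1-\xi)}P$ for $\xi\le1$, and $\xi|P'|\lesssim1$ for $\xi\ge1$.
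\item[(iv)] $1-Ce^{-cm(1-\xi)}\le Q_*\le\xi^{-m\alpha}$ for $\xi\le1$, and $Q_*\lesssim\xi^{-cm}$ for $\xi\ge1$. Also $Q_*(1+\kappa_*y/m)\to1/(1+e^y)$ locally uniformly in $y$.
\item[(v)] $j_*\gtrsim1$ on $[1,2-z]$. For $\xi\le2-z$, the variance of $B_\xi(y)=\1_{y\le\xi}\,Q_*(\xi-y)$ under the probability measure $yq_*(y)\,dy$ is $\lesssim\xi q_*(\xi)/m+\nl\1_{\xi\ge1}$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\alpha=e^{-L}$ with $1.4m\le L\le1.5m$, and put $\lambda=m\alpha$. We first work on a different scale and solve
\begin{equation}\label{shoot}
-\xi P'=\alpha P+J/m,\qquad\xi^\alpha P(\xi)\to1\ \text{ as }\xi\to0,
\end{equation}
where $Q=P^m$ and $J=J[Q]$. In integrated form this is
\[
\xi^\alpha P=1+\frac1{2m}\Big(\xi^\alpha\,Q*Q-(1+\alpha)\int_0^\xi y^{\alpha-1}\,Q*Q\,dy\Big).
\]
Near $0$, the contraction principle gives a unique solution $\xi^\alpha P$, analytic in $\xi^\sigma$. Away from $0$, write $Q*Q=2\int_0^{\xi/2}Q(y)Q(\xi-y)\,dy$ to obtain a Volterra equation with an integrable kernel. So the solution continues while it is bounded, is $C^1$, and depends continuously on $L$. By \eqref{shoot} it decreases strictly, and $Q\le\xi^{-\lambda}$, up to its first zero. All estimates below hold up to that zero.

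\emph{Before the front.} Put $W=-\xi Q'=\lambda Q+P^{m-1}J$ and $I=I[Q]=\int_0^\xi W$. Gronwall's inequality for singular kernels gives $W\lesssim\lambda\xi^{-\lambda}$ on $(0,2]$. We claim that
\begin{equation}\label{sing}
\int_0^\xi W(y)\big(Q(\xi-y)^2-1\big)_+dy\lesssim\lambda\big(\lambda+I(\xi)\big).
\end{equation}
This is clear for $\xi\le2$. For $\xi\ge2$ the integral is $\lesssim\lambda\sup_{[1,\xi]}W$, and $W(\xi)$ is at most $\lambda+I(\xi)$ plus the integral. Hence $\sup_{[1,\xi]}W\lesssim\lambda+I(\xi)$, which proves \eqref{sing}.

It follows that $I'\le(1+C\lambda)(\lambda+I)$ for $\xi\ge1$. So for $1\le\xi\le10L$ we have $I+W\lesssim\lambda e^\xi$ and $1-Q\lesssim\lambda e^\xi/\xi$. Inserting these bounds in the definition of $J$ gives
\[
|J-I|\lesssim\lambda^2(1+\xi)e^\xi\le\nl\min(1,\lambda e^\xi)\qquad(\xi\le1.9L).
\]
Therefore $(\lambda+I)'\ge\min(Q,1)(\lambda+I)-\nl\lambda e^\xi$ on this range. As $\int_0^L(1-Q)_+\lesssim1$, we get $\lambda+I\asymp\lambda e^\xi$ on $[0,L]$. By \eqref{shoot}, $P(L)\ge1-C/m$. Hence $W\gtrsim\lambda+I$ on $(0,L]$, $I(L)\asymp m$, and $c\le Q(L)\le1-c$.

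\emph{At and beyond the front.} On $[L,1.9L]$ we have $J\gtrsim m$, so $-P'\gtrsim1/m$. Together with monotonicity, this gives, for $1\le\xi\le10L$,
\begin{equation}\label{loc}
|Q-\1_{\xi<L}|\lesssim e^{-c|\xi-L|},\qquad I=L(1-Q)+O(1).
\end{equation}
In particular $Q'=-Q(1-Q)+o(1)$ for bounded $|\xi-L|$. If $\xi\le2L-m^{1/10}$, then $y$ or $\xi-y$ is at most $L-m^{1/10}/2$, so $J=I+O(\nl)$. For every $\xi\ge2$, splitting the integral for $J$ at $\xi/2$ and using $W\lesssim P^{m-1}(\lambda+I)$ near $y=\xi$ gives
\begin{equation}\label{tailJ}
J(\xi)\lesssim\xi P(\xi/2)^{m-1}.
\end{equation}
Thus $J\lesssim m$ up to $10L$, and $J\le\nl$ on $[2L+m^{1/10},10L]$. Integrating \eqref{shoot},
\begin{equation}\label{shape}
P(\xi)=1-\frac Lm\log\min(\xi/L,2)+o(1)\qquad(L\le\xi\le10L).
\end{equation}

\emph{Shooting.} Consider the envelope $\bar P(\xi)=0.01(3L/\xi)^2$ for $\xi\ge3L$. Until $P$ exceeds it, \eqref{tailJ} and \eqref{shape} give $J\le\nl(L/\xi)^{10}$. At a first contact, therefore, $-\xi P'<2\bar P=-\xi\bar P'$, and $P$ crosses the envelope. At a first zero of $P$ we have $P'<0$. So the set of $L$ for which $P$ exceeds $\bar P$ before vanishing is open, and so is the set for which it vanishes first. These sets are disjoint. By \eqref{shape} they contain $1.4m$ and $1.5m$ respectively, because $1.4\log2<0.98$ and $1.5\log2>1$.

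Some $L$ belongs to neither set, and we fix it. Then $P>0$ everywhere, $P\le\bar P$ beyond $3L$, and $\xi^\alpha P=m^{-1}\int_\xi^\infty y^{\alpha-1}J\,dy$ is negligible for $\xi\ge2L+m^{1/10}$. By \eqref{shape}, $L/m\to1/\log2$.

Let $X_*=\int Q=L+O(1)$. Replacing $P(\xi)$ by $P(X_*\xi)$ and putting $\kappa_*=m/X_*$ gives \eqref{prof}, (i)--(iv) and the first part of (v). For the variance, return to the unscaled variables. If $\xi\le X_*$, then $\int B_\xi^2W\lesssim\lambda+I(\xi)\lesssim W(\xi)$ by \eqref{sing}. If $X_*\le\xi\le2L-m^{1/10}$, then $\int(B_\xi-1)^2W\lesssim mQ(\xi)+\nl\lesssim W(\xi)+\nl$. Dividing by $X_*\asymp m$ completes (v).
\end{proof}

\section{Subcritical Regime: Proof of Theorem 1}\label{sec:sub}

\subsection{Rescaling}

We choose constants in the order $C_0,b,\eta_1,\eta_2,\eta_3$. The first is large and depends only on $k_0$. The others are small, and $b\le1/(100C_0)$. We then choose a function $\vartheta$, and finally $m$. Constants that depend on $\vartheta$ are marked as in $\lesssim_\vartheta$, except in the statements of Lemmas~\ref{lem:lyap} and~\ref{lem:wake}. The terms $o(1)$, $\nl$ and $m^C$ may always depend on $\vartheta$.

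Let $\nu(du)=mu^{m-1}du$ on $(0,\infty)$ and $x_*=P^{-1}$, so that $\int x_*\,d\nu=1$. The entropy function $H(p)=-p\log p-(1-p)\log(1-p)$ satisfies $\int_0^1H/(p(1-p))=\int_0^1H'^2=\pi^2/3$. By Proposition~\ref{prop:P}(iii) and (iv), $m(x_*-1)$ has bounded fourth moment under $x_*d\nu$, and as a function of $p=u^m$ it tends to $(\log 2)H'(p)$ locally uniformly on $(0,1)$. Approximating $3H/\pi^2$ in $H_0^1(0,1)$, we find a nonnegative $\vartheta\in C_c^\infty(0,1)$ such that $\theta(p)=\vartheta(p)/(p(1-p))$ has integral $1$, $\|\vartheta'\|_2\le1$, and, for large $m$,
\begin{equation}\label{theta}
\Big\|m(x_*-1)-\frac{\pi^2\kappa_*}3\vartheta'(u^m)\Big\|_{L^2(x_*d\nu)}\le\eta_3.
\end{equation}

For a size scale $K$ and an amplitude $A$, put $S(\xi)=T(t,K\xi)/A$ and $Q=S^m$. Let $x(u)=\inf\{\xi:S(\xi)\le u\}$ be the size at \emph{rank} $u$, and let
\[
X=\int Q\,d\xi=\int x\,d\nu,\qquad V=\log\frac{\int x\,\theta(u^m)\,d\nu}{\int x_*\,\theta(u^m)\,d\nu}.
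\]
Thus $V$ is the displacement of the front from that of the profile. Starting from $K=A=1$ and $\tau=0$, we define $K$, $A$ and a new time $\tau$ by
\begin{gather*}
\frac{d\tau}{dt}=2A^{2m-1}KX,\qquad\frac{K'}K=\kappa:=\kappa_*+\eta_2m^{-2}V,\\
-\frac{A'}A=a:=a_*-\int_0^b(Q-Q_*)\,d\xi.
\end{gather*}
Here and below a prime on a function of time denotes $d/d\tau$. The right-hand sides are locally Lipschitz in $(K,A)$. With $j=J[Q]/X$, the rate equations become
\begin{equation}\label{resc}
\partial_\tau S=j+\kappa\,\xi\partial_\xi S+aS,
\end{equation}
and $P$ is a stationary solution.

Define $\ell$ by $\ell(1)=0$ and $y\ell'(y)=\omega(y)$, where $\omega(y)$ equals $y/b$ on $[0,b]$, $1$ on $[b,1/b]$, and $\sqrt{by}$ on $[1/b,\infty)$. Thus $\ell=\log$ on $[b,1/b]$, and $\ell'$ is bounded and Lipschitz. Let $\varphi(v)=e^{-v}-1+v$ for $|v|\le3\log(1/b)$, continued quadratically as a $C^2$ function. Our distance from the profile is
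\[
E=\int_0^\infty\varphi(v)\,du,\qquad v=\ell(x)-\ell(x_*).
\]
Call a rank \emph{low} if $\min(x,x_*)\le b$, \emph{top} if $u<1/3$, and \emph{middle} otherwise. Put
\[
h=x-x_*,\quad\Delta_1=\int_{\rm low}|h|\,d\nu,\quad\Delta_2=\int_{\rm low}h^2d\nu,\quad Y=\min\big(1,\sqrt{E/\alpha}\big).
\]
We call the solution \emph{regular} at time $\tau$ if, for a fixed negligible $\nl$,
\begin{equation}\label{reg}
\begin{gathered}
1-\nl\le Q(\xi)\le(1+\nl)\xi^{-\nl}\quad(\xi\le4b),\\
x(1/3)\le C_0,\qquad\int S\le C_0,\qquad C_0^{-1}\le X\le C_0.
\end{gathered}
\end{equation}
Regularity implies that $E,|V|\lesssim1$, that the low ranks form an interval $[u_1,\infty)$ with $|u_1-1|\le\nl$, and that
\begin{equation}\label{lowmass}
|a|+\Delta_1+\Delta_2+\int_{\rm low}(\sqrt x+\sqrt{x_*})\,d\nu\le\nl.
\end{equation}

Theorem~\ref{thm:sub} follows from three lemmas, proved in Sections~\ref{sec:lyap}--\ref{sec:wake}.

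\begin{lem}\label{lem:lyap}
While the solution is regular, there is an absolutely continuous $\cL=(1+o(1))E$ with
\[
\cL'\le-cm^{-2}\cL+m^C\big(\Delta_1^2+\Delta_2+(\Delta_1+|a-a_*|)Y\big).
\]
\end{lem}

\begin{lem}\label{lem:reg}
The rescaled solution exists and is regular for all $\tau\ge0$.
\end{lem}

\begin{lem}\label{lem:wake}
While the solution is regular and $E\le\nl$, there is a finite absolutely continuous $F\ge0$ with
\[
\int_0^{2b}(Q-Q_*)^2\lesssim e^{2bm}F,\qquad F'\le-cF+m^Ce^{-1.7m}(E+\Delta_1^2+\Delta_2).
\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
By Lemmas~\ref{lem:lyap} and~\ref{lem:reg} and \eqref{lowmass}, $\cL'\le-cm^{-2}\cL+\nl$. So $E\le\nl$ from some time on, and Lemma~\ref{lem:wake} applies. On low ranks $|h|\lesssim|x\wedge2b-x_*\wedge2b|$, and $q_*\ge m\alpha Q_*/\xi\ge\alpha$ on $(0,2b]$. By \eqref{area},
\[
\Delta_1^2+|a-a_*|^2+\alpha\Delta_2\lesssim\int_0^{2b}(Q-Q_*)^2\lesssim e^{2bm}F.
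\]
Since $e^{2bm}/\alpha\le e^{1.5m}$ and $Y^2\le E/\alpha$, we obtain
\[
\cL'\le-cm^{-2}\cL+m^Ce^{1.5m}F,\qquad F'\le-cF+m^Ce^{-1.7m}\cL.
\]
Hence $\cL+e^{1.6m}F$ decays exponentially in $\tau$. So do $V$, $a-a_*$, $X-1$ and $\|S-P\|_1=\int|h|\,du$; for the last, use $|h|\lesssim|v|(1+\sqrt x+\sqrt{x_*})$ on the ranks that are not low.

It follows that $Ke^{-\kappa_*\tau}$ and $Ae^{\alpha\kappa_*\tau}$ have positive limits. Thus $\chi=AK\int S\to\infty$, so $t\to t_c$, and
\[
t_c-t=\int_\tau^\infty\frac{d\tau'}{2A^{2m-1}KX}\sim\text{const}\cdot e^{-\sigma\kappa_*\tau}.
\]
With $\eps=t_c-t$ this gives $K\sim K_0\eps^{-1/\sigma}$ and $A\sim A_0\eps^\beta$.
\end{proof}

\subsection{Motion of the Front}

In this subsection and the next the solution is regular. Put $f=x/X-x_*$, so that $\int f\,d\nu=0$. Write $f=x_*r+f_1$, where $f_1=h/X$ on low ranks and $f_1=0$ elsewhere. Then $\int|f_1|\,d\nu\lesssim\Delta_1$, and $1+r=e^v/X$ on middle ranks. Let
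\[
s^2=\int r^2x_*\,d\nu .
\]
This measures how much the front differs from that of the profile in shape.

\begin{lem}\label{lem:front}
We have
\[
V'=m\int f\,\vartheta'(u^m)\,d\nu-(\kappa-\kappa_*)+O_\vartheta\big(s+ms^2+m^C(\Delta_1+|a-a_*|)\big).
\]
\end{lem}

\begin{proof}
Constants in this proof may depend on $\vartheta$. Let $\tilde Q(\xi)=Q(X\xi)$, with sizes $\tilde x=x_*+f$. Put $\tilde I=I[\tilde Q]$, $I_*=I[Q_*]$ and $\theta_1(p)=\theta(p)p^{1-1/m}$. Since $\int x\theta\,d\nu=\int d\xi\int_0^{Q(\xi)}\theta$, equation \eqref{resc} gives
\[
V'+\kappa=m\,\frac{\int\theta_1(\tilde Q)J[\tilde Q]\,d\xi+a\int\theta(\tilde Q)\tilde Q\,d\xi}{\int\tilde x\,\theta\,d\nu}.
\]
The fraction is bounded by \eqref{intJ}, so we may assume that $s$ is below a small constant $s_0$. For the profile the fraction equals $\kappa_*/m$. The two denominators are $1+O(s+1/m)$ and differ by $O(s)$. Also $\|\tilde Q-Q_*\|_1=\int|f|\,d\nu\lesssim s+\Delta_1$, which handles the terms containing $a$. It remains to show that
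\begin{equation}\label{goal}
\int\theta_1(\tilde Q)J[\tilde Q]-\int\theta_1(Q_*)j_*=\int f\vartheta'\,d\nu+O(s/m+s^2+\Delta_1).
\end{equation}

Put $\tilde M(y)=\int\theta_1(\tilde Q(\xi))\big(\tilde I(\xi)-\tilde I(\xi-y)\big)d\xi$, and define $M_*$ likewise. The left side of \eqref{goal} is
\begin{equation}\label{split}
\int\big(M_*(\tilde x)-M_*(x_*)\big)d\nu+\int(\tilde M-M_*)(\tilde x)\,d\nu.
\end{equation}
Let $b'=b/(4C_0)$. On ranks that are not low, $\tilde x,x_*\ge4b'$. Since $\tilde x$ is monotone, for small $s_0$ both $\theta_1(\tilde Q)$ and $\theta_1(Q_*)$ vanish outside $|\xi-1|\le b'$. Hence $M_*'$ is bounded, and $M_*'(y)\lesssim I_*(1-3b')\le\nl$ for $y\ge4b'$. As $\int_{\rm low}|f|\,d\nu\lesssim\Delta_1+\nl s$, the first integral in \eqref{split} is $O(\Delta_1+\nl s)$.

For the second integral, we first treat the low ranks. The function $\theta_1(Q_*)$ is $O(m)$-Lipschitz, and $\|\tilde I-\tilde I(\cdot-y)\|_2^2\le y$. Applying \eqref{area} in a horizontal strip containing the support of $\theta$ gives $\|\theta_1(\tilde Q)-\theta_1(Q_*)\|_2\lesssim\sqrt m\,s$. So for bounded $y$,
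\[
|(\tilde M-M_*)(y)|\lesssim my\int_0^2|\tilde I-I_*|+\sqrt{my}\,s\lesssim m\sqrt y\,(s+\Delta_1).
\]
By \eqref{lowmass}, the low ranks contribute at most $\nl(s+\Delta_1)$.

The other ranks have $\nu$-measure $1+O(\nl)$, and for $y\ge4b'$,
\[
\big|(\tilde M-M_*)(y)-(\tilde M-M_*)(\infty)\big|\lesssim\nl(s+\Delta_1)+\int_0^{1-3b'}|\tilde Q-Q_*|.
\]
Compute the last integral horizontally. Ranks that are low or have $x_*\le1-b'$ contribute $O(\Delta_1+\nl s)$. The remaining ranks contribute only where $|r|\gtrsim1$, hence $O(s^2)$ in total.

Finally, regard sizes as functions of $p=u^m$. Then $\tilde M(\infty)=\mathsf B(\tilde x,\tilde x)$ and $M_*(\infty)=\mathsf B(x_*,x_*)$, where
\[
\mathsf B(y_1,y_2)=\int y_1(p)\,\frac d{dp}\Big(\theta_1(p)\int_p^\infty y_2\Big)dp.
\]
On the support of $\theta$ we have $x_*=1+O(1/m)$ and $\int_p^\infty x_*=1-p+O(1/m)$. Hence $\mathsf B(f,x_*)=\int f\vartheta'+O(s/m)$. Also $\mathsf B(x_*,f)=\mathsf B(x_*-1,f)=O((s+\Delta_1)/m)$ and $\mathsf B(f,f)=O(s^2+\Delta_1)$. This proves \eqref{goal}.
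\end{proof}

\subsection{The Lyapunov Function: Proof of Lemma~\ref{lem:lyap}}\label{sec:lyap}

Put $w=v-V$ and
\[
N^2=\int_0^{u_1}w^2du,\qquad N_z^2=\int_{x_*>2-z}w^2du,\qquad U^2=E+\Delta_1^2+\Delta_2.
\]
The available dissipation and the admissible errors are
\begin{align*}
\cD&=s^2+m^{-2}(N^2+V^2)+m^{-1/2}N_z^2,\\
\cH&=\nl E+m^C\big(\Delta_1^2+\Delta_2+(\Delta_1+|a-a_*|)Y\big).
\end{align*}
Terms $\nl U^2$ and $m^C\Delta_1U$ can be absorbed in $\cH$. Since $E\lesssim N^2+V^2+\Delta_2$, it suffices to prove $\cL'\le-c\cD+\cH$.

On middle ranks $x,x_*\in[b,C_0]$. On top ranks $b\le x,x_*\lesssim1/u$, and $u^{-C}d\nu\le\nl\,du$ for every fixed $C$. Hence, for $i=1,2$,
\begin{equation}\label{exc}
\int_{\rm low\,\cup\,top}(x+x_*)\,d\nu\le\nl,\qquad\int_{\rm low\,\cup\,top}(1+x+x_*)|h|^i\,d\nu\lesssim\nl U^i+\Delta_i.
\end{equation}
Over all ranks these integrals are $O(1)$ and $O(mU^i)$. It follows that $|X-1|$, $s$ and $N$ are at most $m^CU$. We also have $N\lesssim1$, $V^2\lesssim_\vartheta mE$, and $|V-\log X|\lesssim_\vartheta s$. On middle ranks $w=\log(1+r)+\log X-V$. Therefore
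\begin{equation}\label{wfront}
\int w^2x_*\,d\nu\lesssim_\vartheta s^2+\cH.
\end{equation}

\paragraph{Definition of $\cL$.}
Let $\zeta(w)=\sqrt{1+w^2}-1$. Let $g$ be continuous, zero on $[0,1]$ and constant on $[4/b,\infty)$, with
\[
\xi g'(\xi)=\eta_1m^{-2}+m^{-1/2}\1_{\xi>2-z}\qquad(1<\xi<4/b).
\]
Define
\begin{align*}
\cC(y,\xi)&=\varphi\big(\ell(y)-\ell(\xi)\big)+g(\xi)\,\zeta\big(\ell(y)-\ell(\xi)-V\big),\\
\cL&=\int\cC(x,x_*)\,du+\frac{\pi^2\kappa_*}{6m^2}\varphi(V).
\end{align*}
We have $g\lesssim m^{-1/2}$. By Proposition~\ref{prop:P}(ii) and (iii), the part of $g(x_*)$ coming from the indicator is $O(m^{-1/2}z^2)$ in $L^1(du)$ and $O(m^{-1/2}z^{3/2})$ in $L^2(du)$. Hence $\cL=E+O(m^{-1/2}E+m^{-2}V^2)=(1+o(1))E$, and
\begin{equation}\label{dV}
\frac{\partial\cL}{\partial V}=\frac{\pi^2\kappa_*}{6m^2}\varphi'(V)+O\big(\eta_1m^{-2}N+m^{-1.85}N_z\big).
\end{equation}

Since $\varphi''\ge b^3$, $\zeta''\ge0$, $|\zeta'|\le1$ and $g'\le2m^{-1/2}\ell'$, we have $\cC_{y\xi}\le0$. Define the Kantorovich potentials by $\Phi(0)=\Psi(0)=0$ and
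\[
\Phi'(y)=\cC_y\big(y,x_*(S(y))\big),\qquad\Psi'(\xi)=\cC_\xi\big(x(P(\xi)),\xi\big).
\]
Integrating along the monotone curve $(x(u),x_*(u))$ gives $\Phi(x)+\Psi(x_*)=\cC(x,x_*)$. Since $\cC_{y\xi}\le0$, the function $\cC(\cdot,x_*(u))-\Phi$ is minimal at $x(u)$. Thus
\begin{equation}\label{kant}
\Phi(y)+\Psi(\xi)\le\cC(y,\xi)\qquad\text{for all }y,\xi.
\end{equation}

For fixed $V$, the integral $\int\cC\,du$ equals $\int dy\int_0^{S(y)}\cC_y(y,x_*(u))\,du$ plus a constant. By \eqref{resc} its derivative is $\int\Phi'(j+aS)\,dy-\kappa\int x\,\cC_y\,du$. This calculation differentiates $T$ only in $t$, at fixed component size. It is justified by the monotonicity of $T$ in $t$, by $\int S\le C_0$, and by the bound $|\Phi'|\lesssim1+y^{-1/2}S^{-1/4}$ for $y\ge1$. We add the identity $0=\int\Psi'(j_*+a_*P)\,d\xi-\kappa_*\int x_*\cC_\xi\,du$, which follows from \eqref{prof}.

Let subscripts $1,2$ denote values at ranks $u$ and $u'$. Then
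\[
\int\Phi'j=X^{-1}\iint x_1\big[\Phi(x_1+x_2)-\Phi(x_1)\big]d\nu\,d\nu,
\]
and $\int\Psi'j_*$ has the same form. Applying \eqref{kant} at $(x_1+x_2,\,x_{*1}+x_{*2})$ gives
\begin{equation}\label{five}
\cL'\le\mathrm I+\mathrm{II}+\mathrm{III}+\mathrm{IV}+\frac{\partial\cL}{\partial V}V'.
\end{equation}
Here, with $\Gamma=\varphi'(v)+g(x_*)\zeta'(w)$ and $k(\xi)=\int f\,B_\xi(x_*)\,d\nu$,
\begin{align*}
\mathrm I&=X^{-1}\iint x_1\big[\cC(x_1+x_2,x_{*1}+x_{*2})-\cC(x_1,x_{*1})\big]d\nu\,d\nu,\\
\mathrm{II}&=-\kappa_*\int\Big[\Gamma\big(\omega(x)-\omega(x_*)\big)+x_*g'(x_*)\zeta(w)\Big]du-(\kappa-\kappa_*)\int\Gamma\omega(x)\,du,\\
\mathrm{III}&=-\int\Psi'k\,d\xi,\\
\mathrm{IV}&=a\int\cC\,du-(a-a_*)\int\Psi'P\,d\xi.
\end{align*}
In integrals over $\xi$, the functions $v$ and $w$ are evaluated at $u=P(\xi)$. By \eqref{prof},
\begin{equation}\label{dens}
\kappa_*|du|=(j_*+a_*P)\,d\xi/\xi.
\end{equation}
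We shall also use
\begin{equation}\label{psi}
-\Psi'=\Gamma\ell'-g'\zeta(w)=\big(\varphi'(V)+O(|w|)\big)\ell'.
\end{equation}

\paragraph{Term I: Mergers.}
Suppose both ranks are middle. The value $v_{12}$ of $v$ after the merger satisfies
\[
e^{-v_{12}}=\frac{x_1e^{-v_1}+x_2e^{-v_2}}{x_1+x_2}.
\]
In this range $\varphi$ is a strictly convex function of $e^{-v}$, so
\[
(x_1+x_2)\varphi(v_{12})-x_1\varphi(v_1)-x_2\varphi(v_2)\le-c(r_1-r_2)^2.
\]
As $v_{12}$ lies between $v_1$ and $v_2$, the terms containing $g$ are $O(m^{-1/2}(w_1^2+w_2^2))$. By \eqref{wfront} they contribute $o(\cD)+\cH$.

For any other pair, put $h_{12}=|h_1|+|h_2|+|V|$. Differentiating $\cC$ along the segment between its two arguments shows that the integrand is
\[
\lesssim x_1\big((x_2+x_{*2})h_{12}^2+|h_2|h_{12}\big).
\]
By \eqref{exc}, these pairs contribute at most $\cH$.

Let $\bar r=\int rx_*\,d\nu=O(\Delta_1)$. Then $2(s^2-\bar r^2)=\iint(r_1-r_2)^2x_{*1}x_{*2}\,d\nu\,d\nu$, and pairs containing a low or top rank contribute at most $\nl U^2$ to this. Symmetrizing over middle pairs, we conclude that
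\begin{equation}\label{T1}
\mathrm I\le-cs^2+o(\cD)+\cH.
\end{equation}

\paragraph{Term II: Dilation.}
The function $G=\varphi'(v)(\omega(x)-\omega(x_*))$ is nonnegative. Consider the ranks with $x_*>1$, none of which is low. On them $(\omega(x)-\omega(x_*))^2\lesssim G$, so the term containing $g\zeta'$ is at most $\frac12\kappa_*\int G+C\int g^2w^2$. The last integral is $o(\cD)$.

Where $\max(x,x_*)<4/b$, the function $w$ is bounded and $\zeta(w)\gtrsim w^2$. Elsewhere $G\gtrsim v^2$, and $v^2\gtrsim w^2$ unless $x_*>3$. The set $\{x_*>3\}$ has negligible measure, and on it we use $w^2\le2v^2+2V^2$. Finally, by \eqref{wfront}, the ranks with $x_*\le1$ contribute $O_\vartheta((s^2+\cH)/m)$ to $N^2$. So the first part of II is at most $-c\eta_1m^{-2}N^2-cm^{-1/2}N_z^2+o(\cD)+\cH$.

For the second part, $\int\Gamma\omega(x)\,du=\varphi'(V)\int_0^{u_1}\omega(x)\,du+O(N+\Delta_1)$, and $\omega(x)\ge1$ on $(0,u_1)$. Since $\kappa-\kappa_*=\eta_2m^{-2}V$, we get
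\begin{equation}\label{T2}
\mathrm{II}\le-(c\eta_1-C\eta_2)m^{-2}N^2-c\eta_2m^{-2}V^2-cm^{-1/2}N_z^2+o(\cD)+\cH.
\end{equation}

\paragraph{Term III: Unequal Rates.}
We first bound the error $\int|w||k|\ell'\,d\xi$ arising from \eqref{psi}. Write $k=k_1+k_2$, where
\[
k_1=\int(r-\bar r)B_\xi(x_*)\,x_*d\nu,\qquad k_2=\bar rj_*+\int f_1B_\xi(x_*)\,d\nu.
\]
On $(0,3/2)$, Minkowski's inequality gives $\|k_2\|_2\lesssim\Delta_1$. There $P>1/3$, so $w$ is bounded, and \eqref{dens} gives $\|w\|_2\lesssim Y$. For $\xi\ge3/2$ we have $Q_*(\xi-1)\lesssim j_*(\xi)$, as one sees by keeping only $1\le y\le3/2$ in the integral defining $j_*$. Hence $|k_2|\lesssim\Delta_1j_*$ there. By \eqref{dens}, $k_2$ contributes $O(\Delta_1(Y+N))\le\cH$ in total.

The function $k_1$ is a covariance under $x_*d\nu$. By Proposition~\ref{prop:P}(v) and \eqref{wfront},
\[
\int_0^{2-z}|w||k_1|\ell'\lesssim sm^{-1/2}\Big(\int w^2x_*\,d\nu\Big)^{1/2}+\nl sN\le o(\cD)+\cH.
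\]
For $\xi\ge2-z$ we use $k_1^2\le j_*\int(r-\bar r)^2B_\xi(x_*)x_*\,d\nu$. By Cauchy--Schwarz, \eqref{dens} and $\xi\ell'^2\lesssim1$,
\[
\int_{2-z}^\infty|w||k_1|\ell'\lesssim N_z\Big(\int(r-\bar r)^2\,\Theta(x_*)\,x_*d\nu\Big)^{1/2},\qquad\Theta(y)=\int_{(2-z-y)_+}^\infty Q_*.
\]
Here $\Theta\le1$, and $\Theta(y)\lesssim z$ for $y\le1+z$. The ranks with $x_*>1+z$ contribute at most $\nl U^2$ to the inner integral. So the bound is $C\sqrt z\,sN_z+\cH$, and $\sqrt z\,sN_z=o(\cD)$ because $z=o(m^{-1/2})$.

The main term of III is $\varphi'(V)\int f\Lambda(x_*)\,d\nu$, where $\Lambda(y)=\int_0^\infty\ell'(y+\xi)Q_*(\xi)\,d\xi$. The function $\Lambda$ is bounded. Since $\|Q_*-\1_{(0,1)}\|_1\lesssim1/m$,
\[
\Lambda(y)=\Lambda(1)-\tfrac12(y-1)+O\big((y-1)^2+|y-1|/m\big).
\]
As $\int f\,d\nu=0$, this gives $\int f\Lambda\,d\nu=-\frac12\int f(x_*-1)\,d\nu+O(s/m^2+\Delta_1)$. By \eqref{theta},
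\begin{equation}\label{T3}
\mathrm{III}\le-\frac{\pi^2\kappa_*}{6m}\varphi'(V)\int f\vartheta'\,d\nu+C\eta_3\frac{s|V|}m+o(\cD)+\cH.
\end{equation}

\paragraph{Term IV: Amplitude.}
We have $|a|\int\cC\,du\le\nl E$ and $|\Psi'|\lesssim(|v|+|V|)\ell'$. The integral $\int|v|\ell'P\,d\xi$ is bounded, because $|v|\lesssim1+P^{-1/2}$ and $P\lesssim\xi^{-2}$. It is also $O(\sqrt{E/\alpha})$, by Cauchy--Schwarz and \eqref{dens}. Hence $\mathrm{IV}\le\cH$.

\paragraph{Conclusion.}
We have $|\int f\vartheta'\,d\nu|\lesssim s$, with a constant independent of $\vartheta$. So Lemma~\ref{lem:front} and \eqref{dV} give
\[
\frac{\partial\cL}{\partial V}V'\le\frac{\pi^2\kappa_*}{6m}\varphi'(V)\int f\vartheta'\,d\nu+C\eta_1\frac{sN}m+o(\cD)+\cH.
\]
The error terms of Lemma~\ref{lem:front} are admissible here because $|\partial\cL/\partial V|\lesssim m^{-1.85}(N+|V|)$, and $N$ and $V$ are bounded. The first term cancels the first term of \eqref{T3}. Thus \eqref{five} yields
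\begin{multline*}
\cL'\le-cs^2-(c\eta_1-C\eta_2)\frac{N^2}{m^2}-c\eta_2\frac{V^2}{m^2}-c\frac{N_z^2}{\sqrt m}\\
+C\eta_1\frac{sN}m+C\eta_3\frac{s|V|}m+o(\cD)+\cH,
\end{multline*}
where $c$ and $C$ depend on neither $\vartheta$ nor the $\eta_i$. Choose $\eta_1$ small, then $\eta_2$ small compared with $\eta_1$, then $\eta_3$ small compared with $\eta_2$. For large $m$ we obtain $\cL'\le-c\cD+\cH$.\qed

\subsection{A Priori Bounds: Proof of Lemma~\ref{lem:reg}}

In this proof $c$ and $C$ depend only on $k_0$, and not on $b$. Put $\delta=e^{-b^2m}$ and $\bar S=b^{-1}\int_0^bS$. By Proposition~\ref{prop:P} there is $E_0=E_0(k_0)$ with $E(0)\le E_0/4$. Assume that on $[0,\tau_1]$,
\begin{equation}\label{boot}
E\le E_0,\qquad S(\xi/2)\le(1+\delta)S(\xi)\ \ (\xi\le4b),\qquad|\bar S-1|\le\sqrt\delta.
\end{equation}
We show that the solution is then regular and that each condition holds with room to spare. Regularity keeps $K^{\pm1}$, $A^{\pm1}$ and $\chi$ bounded on bounded intervals of $\tau$, so the lemma will follow by continuity.

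\paragraph{Regularity.}
The last two conditions in \eqref{boot} give the first line of \eqref{reg}, and $|a|\le\nl$. On $1/6\le u\le1/3$ we have $x_*\le2$, so $E\le E_0$ gives $x(1/3)\le C$. Hence $|V|\le C+\log(1/b)$ and $\kappa=\log2+o(1)$. By \eqref{intJ}, $M=\int S$ satisfies $M'=X-(\kappa-a)M$, while $X\le C+3^{1-m}M$. So $M,X\le C$.

For the lower bound on $X$, note first that $\int_{x>b}du/x\le C$. Indeed, on ranks $u\ge1/3$ with $x>b$ and $x_*\ge1/2$ we have $1/x\le2e^{-v}\le4\varphi(v)+4$. The ranks $u<1/3$ are covered by monotonicity, and those with $x>b$ and $x_*<1/2$ have negligible measure. Apply \eqref{count} over $[\tau,\tau+1]$ with $y=bK(\tau)$. After rescaling, it gives $\int_\tau^{\tau+1}d\tau'/X\le C$. Since $A^mKX=\int T^m$ is nondecreasing and $X(0)\ge1$, we get $X\ge c$ at all times.

This proves \eqref{reg} with $C_0$ independent of $b$. Lemma~\ref{lem:lyap} and \eqref{lowmass} now give $E\le E_0/2$. Also $X\le17b+C_0Q(16b)+\nl$, so $Q(16b)\ge c$.

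\paragraph{The Second Condition.}
Fix a size $y$. We show that $T(t,y/2)\le(1+\delta/2)T(t,y)$ whenever $\xi=y/K\le5b$. This is trivial for $y\le8b$. Otherwise let $A_y$ be the value of $A$ when $\xi=8b$. Let $F_y$ be the tent function supported on $[y/4,2y]$ with peak $1$ at $y/2$, and put $Z=yA_y^{-1}\sum_kF_y(k)\mu_k/k$. When $\xi=8b$ we have $Z\le C$.

A merger of sizes $l\le k$ increases the sum of $F_y$ only if $y/8<k<y/2$, and then by at most $4l/y$. A merger of size $k$ with a component larger than $2y$ decreases it by $F_y(k)$. For $5b\le\xi\le8b$, condition \eqref{boot} and $Q(16b)\ge c$ therefore give
\[
Z'\le Cm^2\delta^2-cbmZ.
\]
This period lasts at least $1/2$. Afterwards the bound on the gain alone gives $Z'\le Cm^2\delta^2\sqrt\xi$, which is integrable in $\tau$. Thus $Z\le Ce^{-cbm}+Cm^2\delta^2=o(\delta)$ whenever $\xi\le5b$, provided $b$ is small. Since $T(t,y/2)-T(t,y)\le2ZA_y$ and $T(t,y)\ge A_y/2$, the claim follows.

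\paragraph{The Third Condition.}
By \eqref{resc}, \eqref{intJ}, \eqref{boot} and the definition of $a$,
\[
\bar S'=b^{-1}\int_0^bj+\kappa\big(S(b)-\bar S\big)+a\bar S=-b\bar S(\bar S^m-1)+O_b(m\delta).
\]
As $\bar S(0)=1$, we get $|\bar S-1|=O_b(\delta)$.\qed

\subsection{The Wake: Proof of Lemma~\ref{lem:wake}}\label{sec:wake}

Since $E\le\nl$, the first line of \eqref{reg} holds for all $\xi\le0.9$, and $|X-1|\le\nl$. Put $d=Q-Q_*$, $D=\int_0^\xi d$, and
\[
\psi_0=\big(e^{-2m(\xi-b)_+}-e^{-1.7m}\big)_+,\qquad\psi=\psi_0+m^{-3}\big(\xi^{-1/2}-b^{-1/2}\big)_+.
\]
These weights are nonincreasing and vanish beyond $0.9$. Let
\[
F=\int\psi\,\mathsf E\,d\xi,\qquad\mathsf E=m\int_P^S(u^m-P^m)\,du.
\]
On $(0,0.9]$ we have $\mathsf E\gtrsim\xi^\nl d^2$, and on $[b,0.9]$ we have $\mathsf E=(\frac12+o(1))d^2$. Consequently
\begin{equation}\label{Fb}
\int\psi_0d^2\lesssim F,\qquad\int(\psi-\psi_0)|d|\lesssim m^{-3/2}\sqrt F,\qquad\sqrt{\psi_0}\,|D|\lesssim\sqrt F.
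\end{equation}
The first bound gives the first assertion of the lemma.

Subtract \eqref{prof} from \eqref{resc}, use $a-a_*=-D(b)$, and integrate by parts:
\begin{align*}
F'={}&\frac mX\int\psi d\,\big(J[Q]-J[Q_*]\big)-mD(b)\int\psi dP-\kappa\int(\xi\psi)'\,\mathsf E\\
&+m\int\psi d\,\big[(X^{-1}-1)j_*+(\kappa-\kappa_*)\xi P'\big]\\
&+m\int\psi\Big[a\,d\,(S-P)+\kappa\xi|P'|\big(d-mP^{m-1}(S-P)\big)\Big].
\end{align*}
By convexity, $d\,(S-P)\lesssim\mathsf E$ and $0\le d-mP^{m-1}(S-P)\le\mathsf E/P$. So by Proposition~\ref{prop:P}(iii) the third line is at most $\nl F$. By the same estimate for $P'$, and since $j_*\le\kappa_*\xi|P'|$, the second line is at most $m^Ce^{-0.9m}U\sqrt F$.

In the first line we use \eqref{diffJ} with $R=0.9$. By \eqref{Fb},
\[
\int\psi|d|\,|D(\xi)-D(\xi-y)|\lesssim\sqrt y\,F.
\]
Since $2d(\xi)d(\xi-y)\le d(\xi)^2+d(\xi-y)^2$, also
\[
\int\xi\psi\,d(\xi)\big(d(\xi-y)-d(\xi)\big)\le\frac12\int d^2\big[(\xi+y)\psi(\xi+y)-\xi\psi(\xi)\big]\lesssim\sqrt y\,F.
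\]
Now $\int_{(0,0.9]}\sqrt y\,\bar q(dy)\le\nl$ and $\bar Q(0.9)=1+O(\nl)$. Hence the first line is at most
\[
m\int\psi_0d\,\big(D-D(b)\big)-m\int\xi\psi d^2-\kappa\int(\xi\psi)'\,\mathsf E+o(F).
\]

On $(0,b)$ the first integral equals $-\psi_0(0)D(b)^2/2\le0$, and $(\xi\psi)'\ge\psi/2$. For $b\le y\le\xi$ we have $\psi_0(\xi)\le e^{-2m(\xi-y)}\psi_0(y)$. By Young's convolution inequality, the range $\xi>b$ contributes at most $\int_b^{0.9}\psi_0d^2$ to the first term. On that range $\kappa<0.7$ gives
\[
-\kappa(\xi\psi)'\,\mathsf E\le0.7m\xi\psi d^2+me^{-1.7m}d^2.
\]
So the first line is at most $-cF+me^{-1.7m}\int_b^{0.9}d^2$.

Finally, at points $(\xi,p)$ between the graphs of $Q$ and $Q_*$ with $\xi\ge b$, we have $p\le2$ and $|p-Q_*(\xi)|\lesssim m|\xi-Q_*^{-1}(p)|$. So \eqref{area} gives $\int_b^{0.9}d^2\le m^CU^2$. Altogether $F'\le-cF+m^Ce^{-1.7m}U^2$.\qed

\section{Vertices in Small Components: Proof of Theorem 2}\label{sec:crit}

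From now on constants may depend on $m$. Fix $\xi\in(0,1)$ and put $k=\xi K(\tau)$. By \eqref{intJ} and \eqref{reg}, $\int_0^yj\lesssim y^{3/2}$ for $y\le1$. Since $K$ grows at rate at least $1/2$ and $|a|\le\nl$,
\[
0\le\int_0^k\big(T(t_c,y)-T(t,y)\big)dy=\int_\tau^\infty AK\int_0^{k/K}j\;d\tau'\lesssim kA(\tau)\sqrt\xi.
\]
Therefore
\[
k^{\alpha-1}\int_0^kT(t_c,y)\,dy=AK^\alpha\Big(\xi^{\alpha-1}\int_0^\xi S+O(\sqrt\xi)\Big).
\]
As $\tau\to\infty$, the factor $AK^\alpha$ has a positive limit and $S\to P$ in $L^1$. Letting $\tau\to\infty$ and then $\xi\to0$, Proposition~\ref{prop:P}(i) shows that the left side has a positive limit as $k\to\infty$. Since $T(t_c,\cdot)$ is monotone, the monotone density theorem gives $T(t_c,k)\sim c_0k^{-\alpha}$.\qed

\section{Supercritical Regime: Proof of Theorem 3}\label{sec:sup}

\subsection{An Upper Bound}

By Theorem~\ref{thm:crit}, $T(t_c,y)\le Cy^{-\alpha}$ for all $y>0$. Fix $y_0$ and let $M(\eps)=\sup_{y\le y_0}y^\alpha T(t_c+\eps,y)$, a continuous nondecreasing function. As $yT(t,y)\le\int_0^yT$, inequality \eqref{intJ} gives $M(\eps)\le C+C\eps y_0^\sigma M(\eps)^{2m}$. By continuity, $M(\eps)\le2C$ as long as $\eps y_0^\sigma$ is below a small constant. Using monotonicity for larger sizes, we obtain
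\begin{equation}\label{up}
T(t_c+\eps,y)\lesssim y^{-\alpha}+\eps^\beta\qquad(\eps,y>0).
\end{equation}

\subsection{The Scaling Function}

For real $L\ge1$ put $T_L(t,\xi)=L^\alpha T(t_c+tL^{-\sigma},L\xi)$. By the definition of $\sigma$, these functions again solve $\partial_tT_L=2J[T_L^m]$ and satisfy \eqref{count}. By \eqref{up}, $T_L\lesssim1+\xi^{-\alpha}$ for $0\le t\le1$.

Fix $R$, and for two values $L,L'$ put
\[
G(t)=\int_0^R\xi^{-1/2}|T_L-T_{L'}|\,d\xi,\qquad d=T_L^m-T_{L'}^m.
\]
Multiply \eqref{diffJ} by $\xi^{-1/2}\operatorname{sgn}d(\xi)$ and integrate over $(0,R)$. Since $\sqrt{\xi+y}-\sqrt\xi\le\sqrt y$,
\[
\frac{dG}{dt}\le C_R\Big(1+\int_{(0,R]}\sqrt y\,\bar q(dy)\Big)\int_0^R|d|\le C_RG.
\]
The last step uses $m\alpha<1/2$. By Theorem~\ref{thm:crit} and dominated convergence, $G(0)\to0$ as $L,L'\to\infty$. So $T_L(1,\cdot)$ converges in $L^1(0,R)$, for every $R$, to a nonincreasing limit $P_+$. Taking $L=\eps^{-1/\sigma}$ proves the first assertion.

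\subsection{Size of the Giant}

Put $\rho_L(t)=T_L(t,\infty)$, so that $\rho_L(1)=\eps^{-\beta}\rho(t_c+\eps)$. Since $\rho_L(1)\le T_L(1,\xi)$ for all $\xi$, we have $\limsup\rho_L(1)\le P_+(\infty)=c_+$.

For the lower bound, let $0<\eta<1$ and $R\ge1$. By \eqref{count} and $(T-\rho)^m\le T^m-\rho^m$,
\[
\int_{1-\eta}^1\big(T_L(t,R)-\rho_L(t)\big)^{2m}dt\le C/R.
\]
Both functions in the integrand increase with $t$, so
\begin{equation}\label{low}
\rho_L(1)\ge T_L(1-\eta,R)-\big(C/(\eta R)\big)^{1/(2m)}.
\end{equation}
The identity $T_L(t,\xi)=t^\beta T_{Lt^{-1/\sigma}}(1,t^{1/\sigma}\xi)$ gives $\liminf T_L(1-\eta,R)\ge(1-\eta)^\beta c_+$. Letting $R\to\infty$ and then $\eta\to0$ shows that $\rho_L(1)\to c_+$.

Finally, $T_L(1/2,R)\ge T_L(0,R)\to c_0R^{-\alpha}$. Since $\alpha<1/(2m)$, inequality \eqref{low} with $\eta=1/2$ and $R$ large gives $c_+>0$.\qed

\end{document}
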